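\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lthm}{Theorem}
\renewcommand{\thelthm}{\Alph{lthm}}
\numberwithin{equation}{subsection}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\Qb}{\overline{\mathbb{Q}}_p}
\newcommand{\OL}{\mathcal{O}_L}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\se}{\mathsf{e}}
\newcommand{\sff}{\mathsf{f}}
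\newcommand{\sE}{\mathsf{E}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\sv}{\mathsf{v}}
\newcommand{\vp}{\varphi}
\newcommand{\Nm}{\mathrm{N}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}

\begin{document}

\title[Cyclotomic twists at non-ordinary primes]{Non-vanishing of cyclotomic twists of Hilbert modular forms at non-ordinary primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\pi$ be a non-CM Hilbert newform over a totally real field $F$, with trivial central character and all weights at least $4$. We prove that, for all but finitely many primes $p$, only finitely many twists of $\pi$ by Dirichlet characters of $p$-power conductor have vanishing central $L$-value. No assumption is made on the slope of $\pi$ at $p$, or on how $p$ decomposes in $F$.

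The proof attaches an overconvergent \'etale $(\vp,\Gamma)$-module in $[F:\QQ]$ variables to the Hecke eigenspace of $\pi$ in completed cohomology. By counting the zeros of exterior products of Mellin transforms, we show that vanishing at the centre would force vanishing at a neighbouring critical point.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The setting}
Let $F$ be a totally real field of degree $d$, and let $p\ge5$ be a prime unramified in $F$. We fix an isomorphism $\mathbb C\cong\Qb$. Let $\pi$ be a cuspidal automorphic representation of $\PGL_2(\mathbb A_F)$ generated by a holomorphic Hilbert newform of weight $(2l_\sigma+2)_\sigma$, and write $\bar\rho_\pi$ for its Galois representation modulo $p$. We fix a Hecke character $\theta$ of $F$ of finite order, unramified above $p$.

Characters of $\Zp^\times$ are viewed as Hecke characters of $F$ by composition with the $p$-adic cyclotomic character, and $L$-functions are normalised to have centre $s=\frac12$. We are concerned with the values $L(\frac12,\pi\otimes\theta\chi)$ as $\chi$ runs through the Dirichlet characters of $p$-power conductor.

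\subsection{Main results}

\subsubsection*{Central values in the cyclotomic tower}
For newforms of weight two over $\QQ$, Rohrlich \cite{Roh84} proved that all but finitely many of these values are non-zero. The same is expected over any totally real field. Rohrlich's later work \cite{Roh89} produces non-vanishing twists by Hecke characters of $F$, and \cite{Xu} treats characters ramified at a single split prime. The cyclotomic characters form a much thinner family: there are about $p^m$ of them modulo $p^m$, while the twists have conductor about $p^{2dm}$.

When $p$ is ordinary and all $l_\sigma\ge1$, there is a $p$-adic argument, given in much greater generality by Dimitrov--Januszewski--Raghuram \cite{DJR} and Januszewski \cite{Jan}. The $p$-adic $L$-function is non-zero, because it interpolates non-central values. It is also bounded, so it has finitely many zeros. See also Van Order \cite{VO}, and Rockwood \cite{Roc} for a non-ordinary case in which plus and minus $p$-adic $L$-functions exist. At a general non-ordinary prime, the $p$-adic $L$-functions of \cite{BDJ,BH} are unbounded. Once the slope is at least $1$, their growth does not prevent them from vanishing at every character of finite order. Our main result removes the ordinary hypothesis.

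\begin{lthm}\label{thm:A}
Suppose that $l_\sigma\ge1$ for all $\sigma$, and that the image of $\bar\rho_\pi$ is not solvable. Then
\[ L(\tfrac12,\pi\otimes\theta\chi)\neq0 \]
for all but finitely many Dirichlet characters $\chi$ of $p$-power conductor.
\end{lthm}

The prime $p$ may be inert in $F$, and the components of $\pi$ above $p$ are arbitrary; they may be supercuspidal. If $\pi$ is not CM, the condition on $\bar\rho_\pi$ holds for all but finitely many $p$ \cite[Proposition~3.8]{Dim05}. For these $p$, the analytic rank of $\pi$ over $F(\mu_{p^m})$ is therefore bounded as $m\to\infty$. Our method does not cover forms with a weight equal to $2$, nor the primes excluded above.

\subsubsection*{A comparison of critical twists}
We deduce Theorem~\ref{thm:A} from a local statement. Let $O$ be the ring of integers of $F_p=F\otimes\Qp$, with norm $\Nm:O\to\Zp$. Put $G=\PGL_2(F_p)$ and $a(u)=\left(\begin{smallmatrix}u&0\\0&1\end{smallmatrix}\right)$. Let $L/\Qp$ be a finite unramified extension receiving the $d$ homomorphisms $\sigma:F_p\to\Qb$. Set $V=\bigotimes_\sigma(\Sym^{2l_\sigma}\otimes\det^{-l_\sigma})$. For $|s|\le\min l_\sigma$, let $\sv_s\in V$ be a non-zero vector with $a(u)\sv_s=\Nm(u)^s\sv_s$.

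Let $\pi_p$ be an irreducible generic smooth representation of $G$ over $\Qb$, realised in its Kirillov model for an additive character of conductor $O$. Consider a character $\kappa=\chi\langle\cdot\rangle^j$ of $\Zp^\times$, where $\chi$ has conductor $p^m$ with $m\ge2$, $j\in\{0,-1\}$, and $\langle\cdot\rangle$ is the projection to $1+p\Zp$. Up to a scalar there is a unique non-zero vector
\[ v_\kappa=\phi\otimes\sv_{-j}\in\pi_p\otimes V \]
such that $\phi$ is supported on $p^{-m}O^\times$ and $a(u)v_\kappa=\kappa(\Nm u)^{-1}v_\kappa$ for $u\in O^\times$. The letter $\eta$ always denotes a character of $\Zp^\times$ of $p$-power order.

\begin{lthm}\label{thm:B}
Suppose that all $l_\sigma\ge1$. Let $\Pi$ be an admissible unitary $L$-Banach representation of $G$ whose locally analytic vectors have the infinitesimal character of $V$, and suppose that $\pi_p\otimes V\subset\Pi\otimes_L\Qb$. Given finitely many $\mu_\nu\in\Pi'\otimes_L\Qb$ and $c_\nu\in\Zp^\times$, put
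\[ \cL(\kappa)=\sum_\nu\kappa(c_\nu)\,\mu_\nu(v_\kappa). \]
Let $(\chi_i)$ be a sequence of finite order characters of $\Zp^\times$ whose conductors tend to infinity. If for each $\eta$ we have $\cL(\chi_i\eta)=0$ for $i\gg0$, then $\cL(\chi_i\langle\cdot\rangle^{-1})=0$ for $i\gg0$.
\end{lthm}

\subsubsection*{An overconvergent module}
For $F_p=\Qp$, one can study $\Pi'$ through Colmez's $(\vp,\Gamma)$-module \cite{Col}. In \S\ref{S:D} we construct a substitute for general unramified $F_p$. It is a finite free \'etale module $D$ over a ring of bounded functions on a neighbourhood of the cyclotomic line (Theorem~\ref{thm:etale}). The construction is an overconvergent variant of the mod $p$ functor $D_A$ of Breuil--Herzig--Hu--Morra--Schraen \cite[\S3.1]{BHHMS}; related coefficient rings appear in \cite{Du}. Finite generation comes from the symbols of the Casimir elements, an idea of Sorgdrager \cite{Sor}.

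\subsubsection*{Mellin transforms and exterior products}
In \S\ref{S:mellin} we specialise $D$ at characters of large conductor. The transition matrices are Mellin transforms of products of Frobenius matrices, as in the theory of logarithmic matrices \cite{LLZ}. In \S\ref{S:comparison} we apply raising operators to an element of $D$ and form a maximal non-zero exterior product of the resulting vectors. Counting zeros shows that this product does not degenerate as the conductor grows, and Theorem~\ref{thm:B} follows by comparing dimensions. The comparison of growth and zeros of determinants goes back to work on universal norms \cite{PR,Ber}. The global argument is in \S\ref{S:global}.

\section{Preliminaries on $p$-adic power series}

\subsection{Notation}
We write $v$ for the valuation with $v(p)=1$, and $\FF$ for the residue field of $L$. Put $U_k=1+p^kO$, $n(b)=\left(\begin{smallmatrix}1&b\\0&1\end{smallmatrix}\right)$ and $\bar n(b)=\left(\begin{smallmatrix}1&0\\b&1\end{smallmatrix}\right)$. Choose a $\Zp$-basis $\alpha_1,\dots,\alpha_d$ of $O$ whose dual basis for the trace form satisfies $\alpha_1^*=1$. Thus $\Tr\alpha_1=1$ and $\Tr\alpha_i=0$ for $i\ge2$. The Iwasawa algebra of $n(O)$ is $\OL[[X]]=\OL[[X_1,\dots,X_d]]$, where $X_i=n(\alpha_i)-1$.

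The Lie algebra $\operatorname{Lie}(G)\otimes_{\Qp}L$ has the standard basis $e_\sigma,\nabla_\sigma,f_\sigma$, obtained by differentiating $n$, $a$, $\bar n$. Put
\[ q_\sigma(x)=(x+l_\sigma)(x-l_\sigma-1). \]
Having the infinitesimal character of $V$ means being killed by the central elements
\begin{equation}\label{eq:casimir}
 e_\sigma f_\sigma+q_\sigma(\nabla_\sigma).
\end{equation}
As a distribution, $e_\sigma$ is equal to $t_\sigma=\sum_i\sigma(\alpha_i^*)\log(1+X_i)$.

\subsection{Functions near the cyclotomic line}\label{ss:rings}
For a rational number $N\ge p$, let $B_N$ be the completion of $\OL[X_1^{\pm1},X_2,\dots,X_d]$ for the Gauss valuation $w_N$ with
\[ w_N(p)=N,\qquad w_N(X_1)=1,\qquad w_N(X_i)=2\quad(i\ge2). \]
It contains $\OL[[X]]$. We write $|f|_N=p^{-w_N(f)/N}$. If $N'\ge N$, then $B_N\subset B_{N'}$ and $w_{N'}\ge w_N$ on $B_N$. In particular, for $f\in B=\bigcup_NB_N$, the norm $|f|_N$ is bounded as $N\to\infty$, and $1+pf$ is a unit of $B$. The ring $B$ is $p$-adically separated, and
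\[ \bar B=B/p=B_N/p=\FF((X_1))\langle X_2/X_1^2,\dots,X_d/X_1^2\rangle \]
is a Tate algebra.

The formula $\vp(n(b))=n(pb)$ defines an $\OL$-algebra map $\vp:B_N\to B_{pN}$. The symbol of $\vp(X_i)$ is $X_i^p$. Hence $|\vp f|_{pN}=|f|_N$, and the monomials with exponents in $[0,p-1]$ form an orthogonal basis of $B_{pN}$ over $\vp(B_N)$. The $n(b)$, with $b$ running through representatives of $O/p$, form another basis.

For $k\ge1$ and $b\in p^kO$, the binomial theorem gives $w_N(n(b)-1)\ge pk$. Modulo $p$ the bound is $p^k$. It follows that $U_1$ acts isometrically on $B_N$ by $a(u)n(b)=n(ub)$, and that for $u\in U_k$,
\begin{equation}\label{eq:small}
 a(u)-1\ \text{ raises $w_N$ by at least $pk-2$ on $B_N$, and by at least $p^k-2$ on $\bar B$.}
\end{equation}

Let $\cB_N\supset B_N$ be the ring of analytic functions on the rigid space
\[ 0<v(X_1)\le1/N,\qquad v(X_i)\ge2v(X_1)\quad(i\ge2). \]
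It is the completion of $L[X_1^{\pm1},X_2,\dots,X_d]$ for the norms $|\cdot|_{N'}$ with $N'\ge N$. It contains $t_\sigma$, whose divisor is reduced, and
\[ |t_\sigma|_{N}=O(N),\qquad \vp(t_\sigma)=pt_\sigma,\qquad a(u)t_\sigma=\sigma(u)t_\sigma. \]
We write $\cR$ for the Robba ring over $L$ in the variable $X_1$.

\subsection{Functions of logarithmic growth}
Let $\zeta_m$ be a primitive $p^m$-th root of unity and put $N_m=(p-1)p^{m-1}$.

\begin{lemma}\label{lem:zeros}
Let $\gamma\in1+p\Zp$ with $\gamma\ne1$. Let $g\ne0$ be an element of the Robba ring over $\Qp$ with $|g|_N=O(N^b)$, and let $z_0,\dots,z_b$ be distinct integers. Put
\[ \epsilon_m=\max_\nu|g(\gamma^{z_\nu}\zeta_m-1)|. \]
If $\epsilon_m$ is bounded as $m\to\infty$, then $\liminf\epsilon_m>0$.
\end{lemma}

\begin{proof}
Let $n_mN_m$ be the number of zeros of $g$ of valuation $1/N_m$, and put $a_m=\log_p|g|_{N_m}$. By the theory of Newton polygons,
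\begin{equation}\label{eq:jensen}
 a_m\ge\sum_{m'<m}n_{m'}(1-p^{m'-m})-O(1).
\end{equation}
We claim that there is a constant $C$ such that, for $0\le s\le b$ and $m\gg0$,
\begin{equation}\label{eq:rouche}
 |g|_{N_m}>C\epsilon_mp^{ms}\quad\Longrightarrow\quad n_m\ge s+1.
\end{equation}
Indeed, $x_\nu=\gamma^{z_\nu}\zeta_m-1$ is a uniformiser of $\Qp(\zeta_m)$. Its minimal polynomial $\Phi_\nu$ satisfies $|\Phi_\nu(x_{\nu'})|\asymp p^{-m}$ for $\nu'\ne\nu$. Choose successively $R_\nu\in\Qp[X_1]$ of degree less than $N_m$ so that
$R=\sum_{\nu\le s}R_\nu\Phi_0\cdots\Phi_{\nu-1}$
agrees with $g$ at $x_0,\dots,x_s$. At any uniformiser of $\Qp(\zeta_m)$, the value of $R_\nu$ has absolute value $|R_\nu|_{N_m}$. Induction on $\nu$ gives $|R_\nu|_{N_m}\le C\epsilon_mp^{m\nu}$. Under the hypothesis of \eqref{eq:rouche} we thus have $|R|_{N_m}<|g|_{N_m}$. So $g$ has as many zeros of valuation $1/N_m$ as $g-R$, which is divisible by $\Phi_0\cdots\Phi_s$. This proves the claim.

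Suppose that $\epsilon_m\to0$ along a subsequence. We show by induction on $s\le b+1$ that $n_m\ge s$ for all $m\gg0$. Assume this for some $s\le b$. Then $a_m\ge sm-O(1)$ by \eqref{eq:jensen}, so \eqref{eq:rouche} gives $n_m\ge s+1$ for infinitely many $m$. Applying \eqref{eq:jensen} again, we get $a_m-sm\to\infty$. As $\epsilon_m$ is bounded, \eqref{eq:rouche} now gives $n_m\ge s+1$ for all $m\gg0$. For $s=b+1$ we obtain $a_m\ge(b+1)m-O(1)$, contradicting the growth of $g$.
\end{proof}

\section{The module attached to a Banach representation}\label{S:D}

In \S\S\ref{S:D}--\ref{S:comparison}, $\Pi$ is as in Theorem~\ref{thm:B}. Let $M$ be the unit ball of $\Pi'$, with the contragredient action of $G$. We write $\psi$ for the automorphism $a(p)^{-1}$ of $M$.

\subsection{Symbols of the Casimir elements}
Let $I$ be the upper triangular pro-$p$ Iwahori subgroup of $G$, and let $\Lambda=\OL[[I]]$. The $\Lambda$-module $M$ is finitely generated and has no $p$-torsion. Put $Y_i=a(\exp p\alpha_i)-1$ and $Z_i=\bar n(p\alpha_i)-1$. Since $p\ge5$, the group $I$ is $p$-valued, with ordered basis $1+X_i$, $1+Y_i$, $1+Z_i$ of valuations $\frac12,1,\frac12$.

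Give $p,X_i,Y_i,Z_i$ the weights $N,1,2,1$. This defines a ring filtration $w_N$ on $\Lambda$ \cite[Proposition~4.2]{ST}. Computing commutators of matrices, one finds
\[ \gr\Lambda=(\gr\bar\Lambda)[P], \]
where $\bar\Lambda=\Lambda/p$ and $P$ is the symbol of $p$. The ring $\gr\bar\Lambda$ has a basis of ordered monomials in $X,Y,Z$. In it the $Y_i$ are central, the $X_i$ commute with each other, as do the $Z_i$, and $[X_i,Z_{i'}]$ is a linear form in $Y$. Put $X_\sigma=\sum_i\sigma(\alpha_i^*)X_i\in\gr\bar\Lambda$, and define $Y_\sigma,Z_\sigma$ in the same way.

Fix a surjection $\Lambda^s\to M$ with kernel $J$. We give $M$ and $\bar M=M/p$ the quotient filtrations.

\begin{lemma}\label{lem:groebner}
For $N\gg0$ we have $\gr M=(\gr\bar M)[P]$.
\end{lemma}

\begin{proof}
Choose finitely many $j_\nu\in J$ such that the symbols of their reductions generate $\gr(J/p)$. Take $N$ larger than the degrees of these symbols, so that $j_\nu$ and its reduction have the same symbol. Any $j\in J$ can be written as $\sum\lambda_\nu j_\nu+pj'$ with $w_N(\lambda_\nu)+w_N(j_\nu)\ge w_N(j)$. We have $j'\in J$, because $M$ has no $p$-torsion. Repeating this with $j'$ and passing to the limit, we see that the symbols of the $j_\nu$ generate $\gr J$.
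\end{proof}

The next result is proved by the method of \cite{Sor}.

\begin{proposition}\label{prop:symbol}
For some $n$, the elements $Y_\sigma^{2p^n}$ and $X_\sigma^{p^n}Z_\sigma^{p^n}$ annihilate $\gr\bar M$ for all $\sigma$.
\end{proposition}

\begin{proof}
Let $n$ be a large multiple of $[\FF:\FF_p]$ and take $N=2p^n$. The completion $M_N$ of $M[1/p]$ for $w_N$ is a base change of the dual of $\Pi^{\mathrm{la}}$ \cite[Theorem~7.1]{ST}. It is therefore killed by \eqref{eq:casimir}. If $T$ is one of $X_i,Y_i,Z_i$, the unique term of least weight in $\log(1+T)$ is $T^{p^n}/p^n$. So $e_\sigma,\nabla_\sigma,f_\sigma$ have symbols
\[ P^{-n}X_\sigma^{p^n},\qquad P^{-n-1}Y_\sigma^{p^n},\qquad P^{-n-1}Z_\sigma^{p^n}. \]
Both $e_\sigma f_\sigma$ and $\nabla_\sigma^2$ have weight $-2nN$, and the other terms of \eqref{eq:casimir} have larger weight. Hence $Y_\sigma^{2p^n}+PX_\sigma^{p^n}Z_\sigma^{p^n}$ kills $\gr M_N=(\gr\bar M)[P^{\pm1}]$. Now compare coefficients of $P$.
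\end{proof}

\subsection{Construction of $D$}
For $N\gg0$, let $D_N$ be the separated completion of $B_N\otimes_{\OL[[X]]}M$ for the tensor product of the filtrations $w_N$. It carries a semilinear action of $a(U_1)$.

\begin{lemma}\label{lem:fg}
There is a finite subset of $M$ which generates $D_N$ over $B_N$ for all $N\gg0$, and whose symbols generate $\gr D_N$.
\end{lemma}

\begin{proof}
The inclusion $\OL[[X]]\to B_N$ is filtered, and on graded rings it kills $X_i$ for $i\ge2$. By Lemma~\ref{lem:groebner}, $\gr D_N$ is therefore generated over $\gr B_N$ by the image of
$\FF[X_1^{\pm1}]\otimes_{\FF[X]}\gr\bar M$.
Since $\alpha_1^*=1$, each $X_\sigma$ acts on this module as the unit $X_1$. By Proposition~\ref{prop:symbol}, it is spanned over $\FF[X_1^{\pm1}]$ by finitely many monomials in $Y,Z$ applied to generators of $\gr\bar M$. We conclude by completeness.
\end{proof}

We define $D$ to be the quotient of $\varinjlim_ND_N$ by its $p$-power torsion. It is a finitely generated $B$-module.

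Let $I'\subset I$ be the principal congruence subgroup of level $p$. Its Iwasawa algebra consists of the power series in $\vp(X_i),Y_i,Z_i$, and $\Lambda$ is filtered free over it on finitely many monomials in $X$. Conjugation by $\psi$ sends these three families of variables to $X_i$, $Y_i$ and $(1+Z_i)^p-1$. Consequently
\[ w_N(\psi\mu)\ge w_{pN}(\mu)/p-O(1)\qquad(\mu\in M). \]
The $\OL[[X]]$-linear map $\mu\mapsto\sum_{b\in O/p}n(b)\otimes\psi(n(-b)\mu)$ therefore extends to $D_{pN}\to B_{pN}\otimes_{\vp,B_N}D_N$. It induces a $B$-linear and $U_1$-equivariant map
\[ \beta:D\longrightarrow\vp^*D=\bigoplus_{b\in O/p}n(b)\otimes D. \]

\begin{theorem}\label{thm:etale}
The $B$-module $D$ is free of finite rank, and $\beta$ is an isomorphism.
\end{theorem}

\begin{proof}
We first show that $\beta$ is surjective modulo $p$. Give $\bar D=D/p$ the filtration induced from some $D_N$. By Lemma~\ref{lem:fg}, this defines the canonical topology on the finite module $\bar D$ over the Tate algebra $\bar B$. The image $\mathcal I$ of $\bar D$ in $\vp^*\bar D$ is a $\bar B$-submodule, hence closed, and it is stable under $U_1$.

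Let $c\in O$ and $u=1+p^kc$. For $y\in\bar D$ we have
\[ a(u)\big(n(b)\otimes y\big)=n(b)\otimes n(cb)^{p^{k-1}}a(u)y. \]
Since $u$ is a $p^{k-1}$-th power in $U_1$, the operator $a(u)-1$ raises the filtration on $\bar M$ by at least $2p^{k-1}$. By \eqref{eq:small} the same is true on $\bar D$. Moreover $(n(cb)-1)/X_1$ is the sum of $\Tr(cb)\in\FF_p$ and an element of positive valuation. Therefore
\[ \lim_{k\to\infty}X_1^{-p^k}\big(a(1+p^kc)-1\big)\big(n(b)\otimes y\big)=\Tr(cb)\cdot n(b)\otimes y. \]
These limit operators preserve $\mathcal I$. They separate the summands, since the trace form on $O/p$ is perfect. Thus $\mathcal I=\vp^*\mathcal I'$ for a submodule $\mathcal I'$ of $\bar D$. It contains the image of $\psi(M)=M$, so $\mathcal I'=\bar D$.

Now let $\mathfrak a$ be a Fitting ideal of $\bar D$. The surjection $\bar D\to\vp^*\bar D$ gives $\mathfrak a\subset\vp(\mathfrak a)\bar B$. An iterate of $\vp$ is the $\#\FF$-th power map of $\bar B$, so $\mathfrak a=\mathfrak a^2$. As $\bar B$ is a noetherian domain, $\mathfrak a$ is $0$ or $\bar B$. Hence $\bar D$ is projective. It is then free, because finite projective modules over a Tate algebra are free \cite{Lut}.

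Lifts of a basis of $\bar D$ generate $D$ by Nakayama's lemma. They are linearly independent, because $D$ has no $p$-torsion and $B$ is $p$-adically separated. Finally $\beta$ is surjective by Nakayama's lemma, and its source and target are free of the same rank.
\end{proof}

Put $\vp(y)=\beta^{-1}(1\otimes y)$. Then $D=\bigoplus_{b\in O/p}n(b)\vp(D)$. The map $\psi:D\to D$ which sends $\sum n(b)\vp(y_b)$ to $y_0$ is compatible with $\psi$ on $M$.

\subsection{Estimates}
Fix a basis $\bb_1,\dots,\bb_r$ of $D$ and identify $D$ with $B^r$. By Lemma~\ref{lem:fg}, we can choose $N_*$ such that $D_N$ maps onto $B_N^r$ for all $N\ge N_*$, and such that the matrix of $\vp$ lies in $\GL_r(B_{N_*})$. The same lemma shows that $M\to B_N^r$ is continuous for $w_N$. Put $\cD_N=\cB_N^r$ and $\cD=\bigcup_N\cD_N$, with the maximum norms $|\cdot|_N$.

\begin{lemma}\label{lem:estimates}
There are constants $C$ and $c_k\to\infty$ such that the following hold for all $N\ge N_*$.
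\begin{enumerate}
\item[(i)] For $u\in U_k$ and $b\in p^kO$, the operator $n(b)a(u)-1$ raises $w_N$ on $\cD_N$ by at least $c_k$.
\item[(ii)] For all $h\ge0$, we have $|\vp^hy|_{p^hN}\le C|y|_N$ and $|\psi^hy|_N\le C|y|_{p^hN}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $w_N(a(u)\bb_\nu-\bb_\nu)\ge w_{N_*}(a(u)\bb_\nu-\bb_\nu)$, and the right side tends to infinity as $u\to1$. Together with \S\ref{ss:rings}, this gives (i). The matrix of $\vp$ and its inverse have $w_N$ bounded below independently of $N$. So (ii) holds for $h=1$ with a constant $p^{C'/N}$, where $C'$ is independent of $N$. The product of these constants over $N,pN,p^2N,\dots$ converges.
\end{proof}

By (i), the action of $U_1$ on $\cD_N$ can be differentiated, which gives commuting operators $\nabla_\sigma$. They satisfy the Leibniz rule, and $\nabla_\sigma(X_i)=\sigma(\alpha_i)t_\sigma(1+X_i)$. In particular $\nabla_\sigma$ is $\cB_N$-linear modulo $t_\sigma$. For $\GL_2(\Qp)$, the following relation is due to Dospinescu \cite{Dos}.

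\begin{lemma}\label{lem:divisible}
We have $q_\sigma(\nabla_\sigma)\cD_N\subset t_\sigma\cD_N$.
\end{lemma}

\begin{proof}
The image of $M$ generates $\cD_N$ and the divisor of $t_\sigma$ is reduced. So it suffices to show, for $\mu\in M$, that $q_\sigma(\nabla_\sigma)\mu$ vanishes at each zero of $t_\sigma$. Suppose that $v(X_1)=1/N'$ at this zero. The map $M\to B_{N'}^r$ extends to a map from $M_{N'}$ to the completion of $\cD_{N'}$ for $|\cdot|_{N'}$. The extension commutes with $\nabla_\sigma$ and with $e_\sigma=t_\sigma$. In $M_{N'}$ we have $q_\sigma(\nabla_\sigma)\mu=-t_\sigma f_\sigma\mu$, and the result follows.
\end{proof}

\section{Mellin transforms and specialisations}\label{S:mellin}

From now on we extend scalars from $\OL$ or $L$ to $\Qb$ in $D$, $\cD$ and $\cR$, without changing the notation.

\subsection{The Mellin transform}
Fix $k_0\ge1$ with $c_k\ge3$ for all $k\ge k_0$. For $k\ge k_0$ and $u\in U_k$, put
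\[ g_k=n(1)a(p^k),\qquad \tau_k(u)=g_k^{-1}a(u)g_k=n\Big(\frac{u-1}{p^k}\Big)a(u). \]
This defines an isometric action of $U_k$ on $\cD$. We abbreviate $\tau_{k_0}$ to $\tau$. Put $T_i=\tau_k(\exp p^k\alpha_i)-1$.

\begin{lemma}\label{lem:mellin}
The map $\fM_k:\sum f_\nu\bb_\nu\mapsto\sum f_\nu(T_1,\dots,T_d)\bb_\nu$ is a well-defined bijection of $D$, and of each $\cD_N$. The difference $\fM_k-1$ raises $w_N$ by at least $c_k-2$, for all $N\ge N_*$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:estimates}(i), $T_i-X_i$ raises $w_N$ by at least $c_k$. So $T_1$ is invertible. For a Laurent monomial $f$, replacing one factor at a time shows that $f(T)-f(X)$ raises $w_N$ by at least $w_N(f)+c_k-2$. The lemma follows by completeness.
\end{proof}

Let $\xi$ be a continuous character of $U_k$ such that the point $x_{k,\xi}=(\xi(\exp p^k\alpha_i)-1)_i$ lies in the domain of $\cB_N$. We put
\[ \ev_{k,\xi}(y)=(\fM_k^{-1}y)(x_{k,\xi})\in\Qb^r\qquad(y\in\cD_N). \]
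Then $\ev_{k,\xi}\circ\,\tau_k(u)=\xi(u)\ev_{k,\xi}$, and the $\bb_\nu$ map to the standard basis. By Lemma~\ref{lem:mellin}, every continuous linear form on $\cD_N$ with the same equivariance factors through $\ev_{k,\xi}$.

\subsection{Characters of large conductor}\label{ss:special}
Fix $m_0$ with $N_{m_0}\ge N_*$. Let $\chi$ be a character of $\Zp^\times$ of large conductor $p^m$. Put
\[ k=m-m_0,\qquad h=k-k_0,\qquad x_\chi=(\chi(\exp p^k)-1,0,\dots,0). \]
The root of unity $\chi(\exp p^k)$ has order $p^{m_0}$. So $x_\chi$ takes only finitely many values, and all $t_\sigma$ vanish at $x_\chi$.

We have $\tau(u)\vp^h=\vp^h\tau_k(u)$ for $u\in U_k$. Moreover $\tau(u)\vp^h\cD=n((u-1)/p^{k_0})\vp^h\cD$ for $u\in U_{k_0}$. Hence every $y\in\cD$ decomposes as
\begin{equation}\label{eq:pieces}
 y=\sum_{u\in U_{k_0}/U_k}\tau(u)\vp^h(y_u),\qquad y_u=\psi^h\tau(u)^{-1}y.
\end{equation}
For $\bz=(z_\sigma)\in\ZZ^d$, let $\xi$ be the character $u\mapsto\chi(\Nm u)\prod_\sigma\sigma(u)^{z_\sigma}$ of $U_{k_0}$, and define
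\[ y[\chi,\bz]=\sum_{u\in U_{k_0}/U_k}\xi(u)\ev_{k,\xi}(y_u)\in\Qb^r. \]
For fixed $y$ and $\bz$ this makes sense when $m\gg0$, and it is independent of the representatives $u$. We identify $z\in\ZZ$ with $(z,\dots,z)$. All estimates below are for $m\to\infty$ with $y$ and $\bz$ fixed, uniformly in $\chi$.

\begin{lemma}\label{lem:transition}
\leavevmode
\begin{enumerate}
\item[(i)] We have $y[\chi,\bz]=H_\xi\ev_{k_0,\xi}(y)$ for a matrix $H_\xi\in\GL_r(\Qb)$ independent of $y$. Both $H_\xi$ and $H_\xi^{-1}$ are bounded.
\item[(ii)] If $y\in D$, then the vectors $y_u(x_\chi)$ are bounded, and
\[ y[\chi,\bz]=\sum_u\xi(u)\,y_u(x_\chi)+o(1). \]
\end{enumerate}
\end{lemma}

\begin{proof}
The map $y\mapsto y[\chi,\bz]$ is continuous and $\xi$-equivariant for $\tau$, so it has the form in (i) for some matrix $H_\xi$. The columns $\bb_\nu[\chi,\bz]$ of $H_\xi$ are bounded, by Lemma~\ref{lem:estimates}(ii) with $N=N_{m_0}$. On the other hand, $(\vp^h\bb_\nu)[\chi,\bz]$ is the $\nu$-th standard basis vector. So $H_\xi$ is invertible, and the columns of its inverse are the $\ev_{k_0,\xi}(\vp^h\bb_\nu)$. These are bounded by the same lemma.

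If $y\in D$, then $|y|_{p^hN_{m_0}}$ is bounded, and hence so is $|y_u|_{N_{m_0}}$. Part (ii) follows, since $\fM_k\to1$ and $x_{k,\xi}-x_\chi\to0$.
\end{proof}

For $y\in D$ and a character $\eta$, define $m_\eta y\in D$ by multiplying the $u$-th term of \eqref{eq:pieces} by $\eta(\Nm u)$. This is independent of $h\gg0$, and $m_\eta m_{\eta'}=m_{\eta\eta'}$. When $m\gg0$ we have
\begin{equation}\label{eq:twist}
 (m_\eta y)[\chi,\bz]=y[\chi\eta,\bz].
\end{equation}

\subsection{Raising and lowering operators}
Differentiating $\tau_k$ in the direction $\sigma$ gives the operator $\delta_{\sigma,k}=\se_{\sigma,k}+\nabla_\sigma$, where $\se_{\sigma,k}=p^{-k}t_\sigma$. Since $[\nabla_\sigma,t_\sigma]=t_\sigma$, Lemma~\ref{lem:divisible} allows us to define a continuous operator
\begin{equation}\label{eq:f}
 \sff_{\sigma,k}=\se_{\sigma,k}^{-1}\,q_\sigma(\delta_{\sigma,k})=p^kt_\sigma^{-1}q_\sigma(\nabla_\sigma)+\delta_{\sigma,k}+\nabla_\sigma.
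\end{equation}
We omit $k$ from the notation when $k=k_0$. We have
\begin{equation}\label{eq:ef}
 \se_\sigma\sff_\sigma=q_\sigma(\delta_\sigma),\qquad\sff_\sigma\se_\sigma=q_\sigma(\delta_\sigma+1).
\end{equation}
Operators attached to different $\sigma$ commute. Conjugation by $\tau_k(u)$ multiplies $\se_{\sigma,k}$ by $\sigma(u)$ and $\sff_{\sigma,k}$ by $\sigma(u)^{-1}$.

Let $\Theta_\sigma$ be the endomorphism induced by $\nabla_\sigma$ on the fibre $\Qb^r$ of $\cD_{N_*}$ at $x_\chi$. The $\Theta_\sigma$ commute. By Lemma~\ref{lem:divisible}, $\Theta_\sigma$ is diagonalisable with eigenvalues in $\{-l_\sigma,l_\sigma+1\}$. Let $1_\sigma\in\ZZ^d$ denote the $\sigma$-th basis vector.

\begin{proposition}\label{prop:limit}
There are matrices $A^\pm=A_\sigma^\pm(\chi,\bz)$, independent of $y\in\cD$, such that
\[ (\se_\sigma y)[\chi,\bz+1_\sigma]=A^+\,y[\chi,\bz],\qquad(\sff_\sigma y)[\chi,\bz-1_\sigma]=A^-\,y[\chi,\bz]. \]
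They satisfy $A^+=z_\sigma+1-\Theta_\sigma+o(1)$ and $A^-=z_\sigma-1+\Theta_\sigma+o(1)$.
\end{proposition}

\begin{proof}
We have $(\se_\sigma y)_u=\sigma(u)^{-1}\se_{\sigma,k}y_u$. By equivariance, $\ev_{k,\xi\sigma}\circ\,\se_{\sigma,k}=A^+\ev_{k,\xi}$ for some matrix $A^+$. This gives the first identity. The columns of $A^+$ are the vectors $\ev_{k,\xi\sigma}(\delta_{\sigma,k}\bb_\nu-\nabla_\sigma\bb_\nu)$. Under $\ev_{k,\xi\sigma}$ the operator $\delta_{\sigma,k}$ becomes the scalar $z_\sigma+1$, and $\nabla_\sigma\bb_\nu$ becomes $(\nabla_\sigma\bb_\nu)(x_\chi)+o(1)$. This gives the estimate for $A^+$. The proof for $\sff_\sigma$ is the same, using \eqref{eq:f}, whose first term tends to $0$.
\end{proof}

\section{Comparison of critical twists}\label{S:comparison}

\subsection{Exterior products}
Put $\sE=\prod_\sigma\se_\sigma$, $\sF=\prod_\sigma\sff_\sigma$ and $\gamma=\exp(p^{k_0})$. We restrict Mellin transforms to the cyclotomic line by means of
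\[ \bh:\cD\longrightarrow\cR^r,\qquad\bh(y)=(\fM_{k_0}^{-1}y)(X_1,0,\dots,0). \]
If $\xi$ is attached to $\chi$ and $z\in\ZZ$, then $\ev_{k_0,\xi}(y)$ is the value of $\bh(y)$ at $\gamma^z\chi(\gamma)-1$.

The kernel of $\bh$ is $\sum_{i\ge2}T_i\cD$, and $\sE,\sF$ commute with $T_i$ for $i\ge2$. So $\sE$ and $\sF$ act on $\cR^r$, semilinearly for the automorphisms $1+X_1\mapsto\gamma^{\mp1}(1+X_1)$. By \eqref{eq:ef}, $\sE\sF$ acts as the non-zero function $\prod_\sigma q_\sigma(p^{-k_0}\log(1+X_1))$. Hence both operators are bijective on $(\operatorname{Frac}\cR)^r$.

\begin{theorem}\label{thm:key}
Let $y\in D$, and let $(\chi_i)$ be a sequence of characters whose conductors tend to infinity. Let $\ell_i$ be linear forms on $\Qb^r$. Assume that:
\begin{enumerate}
\item[(a)] for each $\sigma$ and each $n>l_\sigma$, the form $y'\mapsto\ell_i((\se_\sigma^ny')[\chi_i,0])$ on $\cD_{N_*}$ is zero for $i\gg0$;
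\item[(b)] for each $\eta$, we have $\ell_i(y[\chi_i\eta,0])=0$ for $i\gg0$.
\end{enumerate}
Then $\ell_i((\sE y)[\chi_i,0])=0$ for $i\gg0$.
\end{theorem}

\begin{proof}
Fix a non-principal ultrafilter on the set of indices; ``almost all'' refers to this ultrafilter. As it is arbitrary, it suffices to prove the conclusion for almost all $i$. We may assume that $x_{\chi_i}$, and hence each $\Theta_\sigma$, is independent of $i$.

Let $\KK$ be the ring of bounded sequences in $\mathbb C_p$, modulo those tending to $0$ along the ultrafilter. It is a complete valued field containing $\mathbb C_p$. We write $\lim$ for the class of a bounded sequence. For subspaces $S_i\subset\Qb^r$, let $\lim S_i\subset\KK^r$ be the set of limits of bounded sequences of vectors in the $S_i$. Choosing orthonormal bases, we see that $\dim\lim S_i=\dim S_i$ for almost all $i$.

Let $\pr$ be the projector onto the joint eigenspace on which $\Theta_\sigma=-l_\sigma$ for all $\sigma$. Let $\cY\subset D$ be the $\Qb$-span of the $m_\eta y$. Let $W\subset\KK^r$ be the span of the vectors $\lim y'[\chi_i,0]$ with $y'\in\cY$.

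\emph{Step 1: $\lim y'[\chi_i,z]\in W$ for all $y'\in\cY$ and $z\in\ZZ$.}
For a continuous function $\omega:1+p^{k_0}\Zp\to\mathbb C_p$, put
\[ \mathcal J(\omega)=\lim\sum_u\chi_i(\Nm u)\,\omega(\Nm u)\,y'_u(x_{\chi_i}). \]
By Lemma~\ref{lem:transition}(ii), $\mathcal J$ is a bounded linear map, and it sends $x\mapsto x^z$ to $\lim y'[\chi_i,z]$. By \eqref{eq:twist}, it sends each $\eta$ into $W$. The characters $\eta$ span a dense subspace of the continuous functions, and $W$ is closed. This proves the assertion.

\emph{Step 2: a maximal exterior product.}
Let $\mathcal S\subset(\operatorname{Frac}\cR)^r$ be the span of the vectors $\bh(\sE^cy')$, for $c\ge0$ and $y'\in\cY$. It is stable under $\sE$, so $\sE\mathcal S=\mathcal S$ by dimension. It is therefore stable under $\sF$ as well. If $\mathcal S=0$ there is nothing to prove. Otherwise choose elements $s_1,\dots,s_t$ of the form $\sE^cy'$ whose images form a basis of $\mathcal S$. Let $g\in\cR$ be a non-zero coordinate of
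\[ \bh(s_1)\wedge\dots\wedge\bh(s_t). \]

Since $|t_\sigma|_N=O(N)$, the norm $|g|_N$ grows at most polynomially in $N$. For fixed $z\in\ZZ$, the values $g(\gamma^z\zeta-1)$ are bounded as $\zeta$ runs through the roots of unity of large $p$-power order; this follows from Lemma~\ref{lem:transition} and Proposition~\ref{prop:limit}. The finitely many Galois conjugates of $g$ over $\Qp$ have the same two properties. Apply Lemma~\ref{lem:zeros} to their product, with all $z_\nu<-\max_\sigma l_\sigma$. We obtain an integer $n>\max_\sigma l_\sigma$ such that
\[ \lim g\big(\gamma^{-n}\chi_i(\gamma)-1\big)\ne0. \]
By Lemma~\ref{lem:transition}(i), the vectors $\lim s_\nu[\chi_i,-n]$ are linearly independent.

Let $S_i$ be the span of the $s_\nu[\chi_i,-n]$. It has dimension $t$ for almost all $i$, and $\lim S_i$ is spanned by the $\lim s_\nu[\chi_i,-n]$. By Proposition~\ref{prop:limit} and Step~1, each of these limits is obtained by applying a polynomial in the $\Theta_\sigma$ to a vector of $W$. Hence
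\begin{equation}\label{eq:prS}
 \pr(\lim S_i)\subset\pr(W).
\end{equation}
If $s\in\cD$ and $\bh(s)\in\mathcal S$, then $\bh(s)\wedge\bh(s_1)\wedge\dots\wedge\bh(s_t)=0$. Therefore
\begin{equation}\label{eq:inS}
 s[\chi_i,-n]\in S_i\quad\text{for almost all }i.
\end{equation}

\emph{Step 3: the matrix of $\sF^n$.}
Let $A_i$ and $A_{\sigma,i}$ be the matrices such that, for $s\in\cD$,
\[ (\sF^ns)[\chi_i,-n]=A_i\,s[\chi_i,0],\qquad(\se_\sigma^ns)[\chi_i,0]=A_{\sigma,i}\,s[\chi_i,-n1_\sigma]. \]
By Proposition~\ref{prop:limit},
\[ \lim A_i=\prod_\sigma\prod_{z=1-n}^{0}(z-1+\Theta_\sigma),\qquad\lim A_{\sigma,i}=\prod_{z=1-n}^{0}(z-\Theta_\sigma). \]
The interval $[1-n,0]$ contains $-l_\sigma$ but not $l_\sigma+1$. So $\lim A_i$ is a non-zero multiple of $\pr$, and the images of the $\lim A_{\sigma,i}$ span $\ker\pr$. For almost all $i$ it follows that
\[ \operatorname{rank}A_i\ge\operatorname{rank}\pr,\qquad\dim\sum_\sigma\operatorname{im}A_{\sigma,i}\ge r-\operatorname{rank}\pr. \]
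On the other hand, by \eqref{eq:ef}, the operator $\sff_\sigma^n\se_\sigma^n$ acts on $s[\chi_i,-n1_\sigma]$ by the scalar $\prod_{z=1-n}^0q_\sigma(z)=0$. Thus $A_iA_{\sigma,i}=0$, and both inequalities are equalities. Using (a), we obtain
\begin{equation}\label{eq:ker}
 \ker A_i=\sum_\sigma\operatorname{im}A_{\sigma,i}\subset\ker\ell_i,\qquad\lim(\operatorname{im}A_i)=\operatorname{im}\pr.
\end{equation}

\emph{Step 4: comparison of dimensions.}
Put $t'=\dim\pr(W)$. By \eqref{eq:prS} and \eqref{eq:ker}, the limit of $S_i\cap\operatorname{im}A_i$ is contained in $\pr(W)$. So this intersection has dimension at most $t'$ for almost all $i$.

Choose $y_1,\dots,y_{t'}\in\cY$ such that the vectors $\pr(\lim y_\nu[\chi_i,0])$ are linearly independent. For almost all $i$, the vectors $A_i\,y_\nu[\chi_i,0]$ are then linearly independent. They lie in $S_i$, by \eqref{eq:inS} applied to $\sF^ny_\nu$. Hence they span $S_i\cap\operatorname{im}A_i$. By \eqref{eq:inS} applied to $\sF^n\sE y$, this space also contains $A_i\,(\sE y)[\chi_i,0]$. Consequently
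\[ (\sE y)[\chi_i,0]\in\ker A_i+\sum_\nu\Qb\,y_\nu[\chi_i,0]. \]
The form $\ell_i$ vanishes on the right side, by \eqref{eq:ker}, \eqref{eq:twist} and (b).
\end{proof}

\subsection{Locally algebraic vectors}
We may take the additive character to be $\mathbf e=\mathbf e_0\circ\Tr$, where $\mathbf e_0$ is a character of $\Qp$ with kernel $\Zp$. In the Kirillov model,
\[ (n(b)\phi)(x)=\mathbf e(bx)\phi(x),\qquad(a(u)\phi)(x)=\phi(ux). \]
For $u_0\in\Zp^\times$, let $\phi_0\in\pi_p$ be the characteristic function of $p^{-m_0}u_0+O$. The space $V_0=\phi_0\otimes V$ is stable under $n(O)$ and $a(U_{m_0})$.

\begin{lemma}\label{lem:extend}
If $m_0$ is large enough, then for every $u_0$ the restriction map $M\to V_0^*$ factors through a continuous map $\lambda:\cD_{N_*}\to V_0^*$ which is $\cB_{N_*}$-linear and $a(U_{m_0})$-equivariant.
\end{lemma}

\begin{proof}
Put $N=N_{m_0}$. The Kirillov function of the newvector of $\pi_p$ equals $1$ on $O^\times$. For $m_0\gg0$, its translate by $a(p^{m_0})$ is fixed by the principal congruence subgroup of level $p^{m_0}$. The vector $\phi_0$ is an $n(O)$-eigencomponent of this translate. So this normal subgroup of $I$ acts trivially on the span of $I\phi_0$.

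It follows that, on the finite-dimensional span of $IV_0$, the eigenvalues of $X_i,Y_i,Z_i$ have valuations at least $1/N,2/N,1/N$ respectively. A matrix over $\Qb$ with integral eigenvalues has bounded powers. Hence the restriction of $\mu\in M$ to $V_0$ has norm $O(p^{-w_N(\mu)/N})$.

On $V_0^*$, the operator $X_1$ has a single eigenvalue, of valuation $1/N$, and $X_2,\dots,X_d$ are nilpotent. Thus $f\in\cB_N$ acts on $V_0^*$ with norm $O(|f|_N)$. We obtain a $B_N$-linear map $D_N\to V_0^*$.

The kernel of the split surjection $D_{N_*}\to B_{N_*}^r$ is finitely generated. By the definition of $D$, its image in $D_N$ is therefore killed by a power of $p$ once $m_0$ is large. The composite $D_{N_*}\to D_N\to V_0^*$ then factors through $B_{N_*}^r$, and we extend it by linearity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Choose $m_0$ in \S\ref{ss:special} so that Lemma~\ref{lem:extend} holds. Let $\chi$ have conductor $p^m$, with $k=m-m_0\ge m_0$. There is $u_0\in\Zp^\times$, unique modulo $p^{m_0}$, such that
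\[ \chi(\Nm u)^{-1}=\mathbf e\big(p^{-m}u_0(u-1)\big)\qquad(u\in U_k). \]
Splitting $(\chi_i)$ into finitely many subsequences, we may assume that $u_0$ and $\chi_i|_{\mu_{p-1}}$ are independent of $i$. Below, $\chi$ has these same invariants and $\kappa=\chi\langle\cdot\rangle^j$ with $j\in\{0,-1\}$.

Put $v'_\kappa=\phi_0\otimes g_k^{-1}\sv_{-j}\in V_0$. Then $\tau_k(u)v'_\kappa=\kappa(\Nm u)^{-1}v'_\kappa$ for $u\in U_k$. We claim that we may take
\begin{equation}\label{eq:birch}
 v_\kappa=\sum_{u\in O^\times/U_k}\kappa(\Nm u)\,a(u)g_kv'_\kappa.
\end{equation}
The right side has the required equivariance. It equals $\phi\otimes\sv_{-j}$ with $\phi$ supported on $p^{-m}O^\times$. If $\chi'(x)=\kappa(x)x^{-j}$, then
\[ \phi(p^{-m}u_0)=\sum_{u\in U_{m_0}/U_k}\chi'(\Nm u)\,\mathbf e(p^{-m}u_0u). \]
In the full Gauss sum over $(O/p^m)^\times$, the cosets of $U_k$ outside $U_{m_0}$ contribute zero. So $\phi(p^{-m}u_0)$ is $p^{-dm_0}$ times the Gauss sum of a primitive character, and it is non-zero. This proves the claim.

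By equivariance, there is a linear form $\ell_\kappa$ on $\Qb^r$ such that
\[ \lambda(y)(v'_\kappa)=\ell_\kappa\big(\ev_{k,\kappa\circ\Nm}(y)\big)\qquad(y\in\cD_{N_*}). \]
It depends only on the restriction of $\kappa$ to $1+p^k\Zp$. We have $\se_{\sigma,k}=g_k^{-1}e_\sigma g_k$. Moreover $e_\sigma^n\sv_0=0$ for $n>l_\sigma$, and $\prod_\sigma e_\sigma$ sends $\sv_0$ to a non-zero multiple of $\sv_1$ because all $l_\sigma\ge1$. Hence the forms $\ell_{\chi_i}$ satisfy condition (a) of Theorem~\ref{thm:key}, and
\begin{equation}\label{eq:shift}
 \ell_\chi\big((\sE y)[\chi,0]\big)=c\cdot\ell_{\chi\langle\cdot\rangle^{-1}}\big(y[\chi,-1]\big)\qquad\text{with }c\ne0.
\end{equation}

For $u\in U_{k_0}$ we have $a(u)g_k=g_{k_0}\tau(u)a(p^h)$. So \eqref{eq:birch} gives, for $\mu\in M\otimes\Qb$,
\[ \mu(v_\kappa)=\sum_{u'\in O^\times/U_{k_0}}\kappa(\Nm u')\,\ell_\kappa\big((g_{k_0}^{-1}a(u')^{-1}\mu)[\chi,j]\big). \]
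Let $\mathcal C$ be a set of representatives for $(1+p\Zp)/(1+p^{k_0}\Zp)$. Each $c_\nu\Nm(u')$ is the product of an element of $\mu_{p-1}$, an element of $\mathcal C$, and a norm $\Nm u$ with $u\in U_{k_0}$. The value of $\kappa$ on the first factor is fixed, and $\kappa(\Nm u)\,y[\chi,j]=(\tau(u)y)[\chi,j]$. We deduce that
\[ \cL(\kappa)=\sum_{x\in\mathcal C}\kappa(x)\,\ell_\kappa\big(y^{(x)}[\chi,j]\big), \]
for elements $y^{(x)}\in D$ independent of $\chi$ and $j$.

Take $\kappa=\chi_i\eta\eta'$, where $\eta'$ runs through the characters of $(1+p\Zp)/(1+p^{k_0}\Zp)$. The hypothesis and the orthogonality of characters show that each $y^{(x)}$ satisfies condition (b) of Theorem~\ref{thm:key}. By that theorem and \eqref{eq:shift}, every term of $\cL(\chi_i\langle\cdot\rangle^{-1})$ vanishes for $i\gg0$.
\end{proof}

\section{Hilbert modular forms}\label{S:global}

Throughout this section the hypotheses of Theorem~\ref{thm:A} are in force.

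\subsection{Completed cohomology}
Fix a sufficiently small compact open subgroup $K^p\subset\PGL_2(\mathbb A_F^{p,\infty})$. For $K_p\subset\PGL_2(O)$ open, put
\[ \mathcal X_{K_p}=\PGL_2(F)\backslash\PGL_2(\mathbb A_F)/K_\infty^\circ K^pK_p, \]
where $K_\infty^\circ$ is the image of $\mathrm{SO}_2(\mathbb R)^d$. Let $\fm$ be the maximal ideal of the tame spherical Hecke algebra attached to $\bar\rho_\pi$. We enlarge the unramified field $L$ so that $\FF$ is its residue field.

Caraiani and Tamiozzo \cite{CT} proved that, if $p$ is odd and $\bar\rho_\pi$ has non-solvable image, the mod $p$ cohomology of a Hilbert modular variety of neat level localised at $\fm$ is concentrated in degree $d$. Our space $\mathcal X_{K_p}$ is the quotient of such a variety by a free action of a finite group. Its localised cohomology vanishes below degree $d$ by the Hochschild--Serre spectral sequence. As $\fm$ is non-Eisenstein, it agrees with the compactly supported cohomology, and so it also vanishes above degree $d$ by Poincar\'e duality.

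Put
\[ \widetilde H_s=\varinjlim_{K_p}H^d_c(\mathcal X_{K_p},\OL/p^s)_\fm,\qquad\widetilde H=\varprojlim_s\widetilde H_s. \]
Concentration in a single degree has the following standard consequences (see \cite{Eme,CT}). The dual $\widetilde M$ of $\widetilde H$ is a finite free $\Lambda$-module, and
\begin{equation}\label{eq:control}
 \widetilde H_s^{K_p}=H^d_c(\mathcal X_{K_p},\OL/p^s)_\fm.
\end{equation}
The locally algebraic vectors of $\widetilde H[1/p]$ are given by classical cuspidal cohomology with algebraic coefficients. The completed Hecke algebra $\mathbb T$ acting on $\widetilde H$ is a complete noetherian local ring, and it carries a deformation of $\bar\rho_\pi$.

Let $\Pi\subset\widetilde H[1/p]$ be the subspace killed by the maximal ideal of $\mathbb T[1/p]$ attached to $\pi$. It is an admissible unitary Banach representation of $G$. A non-zero vector in $(\pi^{p,\infty})^{K^p}$, together with a character of $\pi_0(F_\infty^\times)$, gives an embedding $\pi_p\otimes V\subset\Pi\otimes_L\Qb$ through the Eichler--Shimura map.

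The following is an instance of the results of Dospinescu--Pa\v sk\=unas--Schraen \cite{DPS}. We recall their argument in our setting.

\begin{proposition}\label{prop:infchar}
The representation $\Pi^{\mathrm{la}}$ has the infinitesimal character of $V$.
\end{proposition}

\begin{proof}
By Sen theory in families, there is an analytic function $\varsigma_\sigma$ on the generic fibre of $\operatorname{Spf}\mathbb T$ such that $4\varsigma_\sigma+1$ is the square of the difference of the two $\sigma$-Sen weights. At a classical point of weight $(2l'_\sigma+2)_\sigma$, its value is $l'_\sigma(l'_\sigma+1)$ \cite{Ski}.

A power of $\fm$ acts on $\widetilde M$ by matrices with entries in the maximal ideal of $\Lambda$. So $\fm$ is topologically nilpotent on each Banach completion $\widetilde M_N$, and $\varsigma_\sigma$ acts compatibly on these completions. Thus
\[ e_\sigma f_\sigma+\nabla_\sigma^2-\nabla_\sigma-\varsigma_\sigma \]
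is an endomorphism of the dual of $\widetilde H[1/p]^{\mathrm{la}}$, which is a finite free module over the distribution algebra of $I$. It becomes zero after tensoring with any irreducible locally algebraic representation of $I$, because $\mathbb T$ acts semisimply on classical cuspidal cohomology. Its matrix entries therefore kill all locally polynomial functions on $I$. These are dense in the locally analytic functions, so the endomorphism is zero. Now specialise at $\pi$.
\end{proof}

\subsection{Modular symbols}
Let $\varepsilon:\mathbb A_F^\times/F^\times F_{\infty,+}^\times\to\Zp^\times$ be the cyclotomic character, normalised so that $\varepsilon=\Nm$ on $O^\times$. Choose a compact open subgroup $U^p\subset\ker\theta$ of the finite ideles away from $p$, with $a(U^p)\subset K^p$. Let $\Delta$ be the group of totally positive units of $F$ lying in $U^p$. These have norm $1$, so $\Delta$ is contained in $O^1=\ker(\Nm:O^\times\to\Zp^\times)$.

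Let $x\in\mathbb A_F^\times$. For every $K_p\supset a(O^1)$, the map $x_\infty\mapsto a(xx_\infty)$ is a proper map from the oriented $d$-manifold $\Delta\backslash F_{\infty,+}^\times$ to $\mathcal X_{K_p}$. These maps are compatible as $K_p$ varies. Integrating over them and using \eqref{eq:control}, we obtain compatible linear forms $\widetilde H_s^{a(O^1)}\to\OL/p^s$. Hence we obtain a continuous linear form on $\Pi^{a(O^1)}$. We extend it to an element $\mu_x\in\Pi'$ by the Hahn--Banach theorem. The value $\mu_x(v_\kappa)$ is independent of the extension, since $v_\kappa$ is fixed by $a(O^1)$.

Let $x_\nu$ run through representatives of the finite group $\mathbb A_F^\times/F^\times F_{\infty,+}^\times U^pO^\times$, and put
\[ \cL(\kappa)=\sum_\nu\theta(x_\nu)\,\kappa(\varepsilon(x_\nu))\,\mu_{x_\nu}(v_\kappa). \]
This is the cohomological expression for Hecke's integral of the automorphic form with Kirillov function $\phi$ at $p$, where $v_\kappa=\phi\otimes\sv_{-j}$; see \cite{Dim13} or \cite[\S4]{BH}.

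Fix the sign $\kappa(-1)=\chi(-1)$. We use the embedding $\pi_p\otimes V\subset\Pi\otimes_L\Qb$ attached to the restriction of $\theta\cdot(\kappa\circ\varepsilon)$ to $\pi_0(F_\infty^\times)$, and to a tame vector whose zeta integrals for $\theta$ compute the local $L$-factors. Such a vector is fixed by $K^p$ if $K^p$ is small enough. With this choice of sign, the archimedean integrals are non-zero multiples of finite Gamma values. The integral at $p$ is that of a non-zero constant function on $p^{-m}O^\times$. The $L$-factors above $p$ are $1$ if $m$ is large. Hence, for $j\in\{0,-1\}$ and $m\gg0$,
\begin{equation}\label{eq:interp}
 \cL(\chi\langle\cdot\rangle^j)=0\quad\Longleftrightarrow\quad L(\tfrac12+j,\pi\otimes\theta\chi\omega^{-j})=0,
\end{equation}
where $\omega$ is the Teichm\"uller character.

\subsection{Non-vanishing of central values}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
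Suppose that $L(\frac12,\pi\otimes\theta\chi_i)=0$ for a sequence $(\chi_i)$ whose conductors tend to infinity. We may assume that $\chi_i(-1)$ is constant. By Shimura's algebraicity theorem \cite{Shi}, the vanishing of such a critical value is preserved when $\chi_i$ is conjugated by an automorphism of $\mathbb C$ fixing the Hecke eigenvalues of $\pi$ and the values of $\theta$. For fixed $\eta$ and $i\gg0$, the character $\chi_i\eta$ is such a conjugate of $\chi_i$. So $\cL(\chi_i\eta)=0$ for $i\gg0$, by \eqref{eq:interp}.

By Proposition~\ref{prop:infchar}, Theorem~\ref{thm:B} applies to $\Pi$. Together with \eqref{eq:interp}, it gives
\[ L(-\tfrac12,\pi\otimes\theta\chi_i\omega)=0\qquad\text{for }i\gg0. \]
Since all $l_\sigma\ge1$, the Gamma factors are finite at $s=-\frac12$. The functional equation therefore gives $L(\frac32,\pi\otimes(\theta\chi_i\omega)^{-1})=0$. This is impossible, because the Euler product converges absolutely at $s=\frac32$.
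\end{proof}

\end{document}
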